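\documentclass[10pt,reqno]{amsart}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\BB}{\mathrm{BB}}
\newcommand{\Fl}{\mathcal F\!\ell}
\newcommand{\dia}{\diamondsuit}
\newcommand{\perf}{\mathrm{perf}}
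\newcommand{\sch}{\mathrm{sch}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bA}{\mathbb A}
\newcommand{\bF}{\mathbb F}
\newcommand{\bG}{\mathbb G}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fO}{\mathfrak O}
\newcommand{\sK}{\mathsf K}

\begin{document}

\title{On the representability of $p$-adic local models at arbitrary level}
\author{Claude}
\date{Autonomous unpublished manuscript}

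\begin{abstract}
We prove that the v-sheaf local model attached to any smooth affine group scheme and any minuscule cocharacter is representable by a flat quasi-projective scheme. This removes from the representability theorem of Ansch\"utz--Gleason--Louren\c co--Richarz the assumptions that the group is reductive and the level parahoric. We also show that every proper rigid subspace of the $B_{\mathrm{dR}}^+$-affine Grassmannian has representable closure in the Beilinson--Drinfeld Grassmannian. The proof descends the determinant line bundle from the Zariski--Riemann space to a projective model, and then contracts that model. The geometric half of the Scholze--Weinstein conjecture does not extend: already for Bruhat--Tits models of $\GL_n$, local models need not be normal or Cohen--Macaulay, nor have reduced special fiber.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

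The bad reduction of Shimura varieties is studied through local models, which are integral models of flag varieties carrying the same singularities. At parahoric level, they were constructed from lattice chains by Rapoport--Zink \cite{RZ96}, and from power series affine Grassmannians by Pappas--Zhu \cite{PZ13}, Levin \cite{Lev16} and Fakhruddin--Haines--Louren\c co--Richarz \cite{FHLR22}. Scholze--Weinstein \cite{SW20} proposed a definition free of choices: one takes the closure of the flag variety in a $p$-adic Beilinson--Drinfeld Grassmannian. The outcome is a priori only a v-sheaf, and \cite[Conjecture 21.4.1]{SW20} predicts that it is a projective scheme with reduced special fiber.

This conjecture is now a theorem. Ansch\"utz--Gleason--Louren\c co--Richarz \cite[Theorem 1.2]{AGLR22} proved representability for all parahoric group schemes, and established the expected geometry outside two families of groups for $p=2,3$. Those exceptions were removed by Gleason--Louren\c co \cite{GL24} for normality and reducedness, by Cass--Louren\c co \cite{CL25} for the description and Frobenius splitting of the special fiber, and by He--Schremmer--Yu \cite{HSY26} for Cohen--Macaulayness. Moduli descriptions of the v-sheaves are the subject of \cite{LRVW26}.

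The definition of Scholze--Weinstein makes sense for every smooth affine group scheme, and for every subvariety of the generic fiber in place of the flag variety. We show that representability holds in this generality, and that the geometric properties do not.

\subsection{Main results}
Let $F/\bQ_p$ be a complete discretely valued field with ring of integers $O$ and perfect residue field $k$. Let $\cG$ be a smooth affine $O$-group scheme whose generic fiber $G$ is connected, but not necessarily reductive. The Beilinson--Drinfeld Grassmannian $\Gr_\cG\to\Spd O$ has generic fiber the $B^+_{\mathrm{dR}}$-affine Grassmannian $\Gr_G$ and special fiber the v-sheaf of the Witt vector affine flag variety $\Fl_\cG$.

We call a conjugacy class $\mu$ of geometric cocharacters of $G$ \emph{minuscule} if its weights on $\Lie G$ are at most $1$. For reductive $G$, this is the usual notion. Let $E$ be the reflex field of $\mu$. The Schubert cell $\Gr_{G,\mu}$ is then closed in $\Gr_{G,E}$ and isomorphic to $\cF_{G,\mu}^\dia$, where $\cF_{G,\mu}$ is the homogeneous space of filtrations of type $\mu$, see Proposition~\ref{prop:orbit}. The \emph{local model}
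\begin{equation}
\cM_{\cG,\mu}\subset\Gr_{\cG,O_E}
\end{equation}
is its v-closure, that is, the smallest closed sub-v-sheaf containing it.

\begin{theorem}[Theorem~\ref{thm:main}, Proposition~\ref{prop:action}]\label{thm:A}
Let $\cG$ be as above and let $\mu$ be minuscule. There is a unique flat, quasi-projective and weakly normal $O_E$-scheme $\cM^\sch_{\cG,\mu}$ with generic fiber $\cF_{G,\mu}$ such that $\cF_{G,\mu}^\dia\cong\Gr_{G,\mu}$ extends to a closed immersion
\begin{equation}
\cM_{\cG,\mu}^{\sch,\dia}\hookrightarrow\Gr_{\cG,O_E}.
\end{equation}
Its image is $\cM_{\cG,\mu}$. The action of $G_E$ extends to an action of $\cG_{O_E}$ on $\cM^\sch_{\cG,\mu}$, through which the positive loop group acts on $\cM_{\cG,\mu}$.
\end{theorem}

If $\cG$ is parahoric, the scheme is projective and we obtain a new proof of \cite[Theorem 1.2(1)]{AGLR22}. The theorem applies equally to the group schemes of concave functions, such as Moy--Prasad groups, to models unrelated to the building, and to non-reductive groups. Projectivity fails in general, see Example~\ref{ex:empty}.

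For reductive $G$ and non-minuscule $\mu$, the Schubert variety is itself not a scheme \cite[Proposition 4.8]{AGLR22}. Our second result says that such a failure in the generic fiber is the only obstruction.

\begin{theorem}[Theorem~\ref{thm:main}]\label{thm:B}
Let $E/F$ be finite, and let $Z\subset\Gr_{G,E}$ be a sub-v-sheaf that is representable by a proper rigid space. Then its v-closure in $\Gr_{\cG,O_E}$ is representable by a flat, quasi-projective and weakly normal $O_E$-scheme, which is projective if $\cG$ is parahoric.
\end{theorem}

Thus, at parahoric level, the v-closure of a closed sub-v-sheaf $Z\subset\Gr_{G,E}$ is a projective $O_E$-scheme if and only if $Z$ is a proper rigid space. The theorem covers every closed subvariety of a flag variety, minuscule or not, that satisfies Griffiths transversality. In particular, every smooth projective variety occurs as some $Z$, see Example~\ref{ex:tangent}. We work over discretely valued fields throughout, and make no claim about subvarieties defined only over a completed algebraic closure.

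It remains to ask whether the geometric part of \cite[Theorem 1.2]{AGLR22} extends as well. The closest relatives of parahoric group schemes are the Bruhat--Tits fixers $\cG_\Omega$ of bounded subsets $\Omega$ of an apartment, and the answer is negative already for them. Call two pointed $\bar k$-schemes of finite type \emph{equivalent} if they are linked by a chain of smooth morphisms and universal homeomorphisms.

\begin{theorem}[Theorem~\ref{thm:cones}, Corollary~\ref{cor:bad}]\label{thm:C}
Let $Y\subset\bA^m_{\bF_p}$ be any closed subscheme, and let $\gamma$ be an $\bar\bF_p$-point of its normal cone $\cC_Y$. There are an integer $r$, a finite set $\Omega$ of vertices in one apartment of $\GL_{2r}$, and a $\bar k$-point $\eta$ of $\cM=\cM^\sch_{\cG_\Omega,\mu}$, where $\mu=(1^r,0^r)$, such that:
\begin{enumerate}
\item $(\cM_{\bar k},\eta)$ is equivalent to $(\cC_{Y,\bar k},\gamma)$;
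\item $\cM_{\bar k}$ is generically non-reduced along every irreducible component through $\eta$.
\end{enumerate}
For suitable $(Y,\gamma)$, the scheme $\cM$ is neither normal nor Cohen--Macaulay.
\end{theorem}

\subsection{Strategy of proof}
If $\mu$ stays minuscule under a suitable embedding $\cG\hookrightarrow\GL_n$, one can take closures inside an ordinary Grassmannian, as in \cite[Lecture 21]{SW20}. In general, \cite{AGLR22} compares $\cM_{\cG,\mu}$ with a scheme constructed beforehand, after computing its special fiber and its specialization map. Neither a candidate scheme nor these computations are available to us. We construct the scheme from the v-sheaf instead.

An embedding of $\cG$ reduces us to $\GL_n$ and a proper subspace $X^\dia\subset\Gr_{\GL_n,E}$. In Section~\ref{sec:gr}, we show that $X$ is finite over a union of flag varieties, so that the determinant of the lattice is an ample line bundle $L$ on $X$. Over a valuation ring, the lattice extends integrally. This produces a point of $\Fl_{\GL_n}$ and an integral structure on $L$. By a compactness argument on the Zariski--Riemann space, both descend to some projective model $\cX$ of $X$, after replacing $L$ by a power. On the special fiber, the resulting line bundle is pulled back from an ample line bundle of Bhatt--Scholze \cite{BS17}. We lift its sections and obtain the desired scheme as the image of $\cX$ in a projective space. Section~\ref{sec:descent} contains the descent and the contraction, and Section~\ref{sec:rep} applies them. Section~\ref{sec:sing} proves Theorem~\ref{thm:C}.

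Several ideas are borrowed. The principle that a flat v-sheaf is controlled by its two fibers and the specialization between them is that of \cite[Theorem 2.37]{AGLR22}, which builds on \cite{Gle20}. Covers by products of valuation rings come from \cite{BS17,Sch17}. The lifting of sections is Keel's argument \cite{Kee99}, carried to mixed characteristic by Witaszek \cite{Wit22}. Our use of Sen polynomials is modeled on Shimizu \cite{Shi18}. Finally, Theorem~\ref{thm:C} combines matrix equations of the kind studied by Faltings \cite{Fal97} with Mn\"ev--Sturmfels universality in the form of Lee--Vakil \cite{LV12}.

\section{Affine Grassmannians}\label{sec:gr}
In this section, we recall the results that we use and study rigid subspaces of the generic fiber.

\subsection{Recollections}
Fix a uniformizer $\pi\in O$ and a completed algebraic closure $C/F$. Let $\breve F\subset C$ be the completed maximal unramified extension, with ring of integers $\breve O$. Let $E\subset C$ be finite over $F$, with residue field $k_E$. We write $\cX_s$ for the special fiber of an $O_E$-scheme $\cX$, and $\cX^\dia$ for the v-sheaf attached to $\Spa(R,R^+)\mapsto\cX(R)$ on perfectoid spaces over $O_E$.

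For an integral perfectoid $O$-algebra $S$, put $A(S)=W_O(S^\flat)$, and let $\xi$ generate the kernel of $A(S)\to S$. We abbreviate the de Rham period rings of a perfectoid Tate $O$-algebra $R$ by $B^+(R)$ and $B(R)$. Then $\Gr_\cG$ classifies $\cG$-torsors over $B^+(R)$ trivialized over $B(R)$, and carries an action of $L^+\cG\colon R\mapsto\cG(B^+(R))$. In particular, $\Gr_{\GL_n}$ classifies lattices $\Xi\subset B(R)^n$. We put $\Xi_0=B^+(R)^n$. We use the following facts.

\smallskip
\noindent\textbf{(V1)} A closed sub-v-sheaf of a small v-sheaf is determined by its underlying set, and a monomorphism from a proper to a separated v-sheaf is a closed immersion \cite[Lemmas 2.1, 2.7]{AGLR22}. A quasi-compact map that is surjective on points is a surjection of v-sheaves \cite[Lemma 12.11]{Sch17}.

\smallskip
\noindent\textbf{(V2)} If $\cY$ is a flat proper $O_E$-scheme, then $|\cY_E^\dia|$ is dense in $|\cY^\dia|$, and weak normalization does not change $\cY^\dia$ \cite[Lemma 2.17, Proposition 2.18]{AGLR22}. The functor $\dia$ is fully faithful on seminormal rigid spaces over $E$ \cite[Proposition 10.2.3]{SW20}.

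\smallskip
\noindent\textbf{(V3)} If $\cG$ is parahoric, for example $\GL_n$, then $\Gr_\cG$ is ind-proper \cite[Theorem 21.2.1]{SW20}. The closed subfunctor $\Fl_{\le N}\subset\Fl_{\GL_n}$ of lattices $\pi^NW_O(R)^n\subset M\subset W_O(R)^n$ is the perfection of a projective scheme. It carries an ample line bundle $\cL_{\det}$ with the following property. Every chain $M=M_N\subset\dots\subset M_0=W_O(R)^n$ whose graded pieces are finite projective $R$-modules identifies the pullback of $\cL_{\det}$ to $R$ with $\bigotimes_i\det(M_i/M_{i+1})$, functorially in the perfect ring $R$ \cite[Theorems 5.7, 8.3, 8.8]{BS17}. For ramified $O$, one views $M$ as a $W(R)$-lattice.

\smallskip
\noindent\textbf{(V4)} There is a closed embedding $\cG\hookrightarrow\GL_n$ such that $Q=\GL_n/\cG$ is quasi-affine \cite[Proposition 1.3]{PR08}. Fix one, together with an equivariant open immersion of $Q$ into an affine $O$-scheme $\bar Q$ of finite type. Let $e\in Q(O)$ be the base point. A lattice $h\Xi_0$ lies in $\Gr_\cG\subset\Gr_{\GL_n}$ if and only if $h^{-1}e\in Q(B^+(R))$. The weaker condition $h^{-1}e\in\bar Q(B^+(R))$ defines a closed sub-v-sheaf $\Gr'\subset\Gr_{\GL_n}$ in which $\Gr_\cG$ is open, as in the proof of \cite[Lemma 19.1.5]{SW20}. In the same way, $\Fl_\cG$ is open in a closed sub-ind-scheme of $\Fl_{\GL_n}$, whose v-sheaf is the special fiber of $\Gr'$.

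\smallskip
In the generic fiber, a geometric point has \emph{type} $\nu=(\nu_1\ge\dots\ge\nu_n)$ if it lies in the $L^+\GL_n$-orbit $\Gr^\circ_\nu$ of $\nu(\xi)\Xi_0$. The locus of type $\le\nu$ is closed, and a map all of whose geometric points have type $\nu$ factors through $\Gr^\circ_\nu$ \cite[Corollary 4.6]{AGLR22}. The Bia{\l}ynicki-Birula map $\BB\colon\Gr_\nu^\circ\to\cF_\nu^\dia$ to the flag variety sends $\Xi$ to the increasing filtration
\begin{equation}\label{eq:BB}
\Fil_i=\mathrm{im}\big(\xi^{-i}\Xi\cap\Xi_0\to\Xi_0/\xi\Xi_0\big).
\end{equation}

\noindent\textbf{(V5)} If $E'\subset C$ is finite over $F$ or $\breve F$, then $\BB$ is bijective on $\Spd E'$-points: Galois stable lattices correspond to filtrations of $(E')^n$ \cite[Proposition 10.4.3]{FF18}. For such a lattice, $\Xi/\xi\Xi=\bigoplus_j(\Fil_j/\Fil_{j-1})\otimes_{E'}C(j)$.

\subsection{Rigid subspaces}

\begin{proposition}\label{prop:rigid}
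Let $Z\subset\Gr_{\GL_n,E}$ be a sub-v-sheaf that is representable by a proper rigid space. Then the type is locally constant on $Z$. Moreover, $Z=X^\dia$ for a seminormal projective $E$-scheme $X$, and $\BB$ is induced by a finite morphism $X\to\coprod_\nu\cF_{\nu,E}$.
\end{proposition}

\begin{proof}
Write $Z=X^\dia$ with $X$ a seminormal proper rigid space. Granting the first claim, $\BB$ is a morphism of rigid spaces by (V2). It is injective on $\bar E$-points by (V5), hence finite, so $X$ is projective by GAGA.

Only finitely many types occur on $X$. To see that their loci are closed, we may pass to a resolution of singularities. So it suffices to show that a family of lattices $\Xi$ has constant type on a smooth connected affinoid $X$ with a toric chart $T_1,\dots,T_d$.

Let $X_m\to X$ be obtained by adjoining the $p^m$-th roots of unity and of the $T_j$, and let $X_\infty$ be the perfectoid limit. We use the decompletion theorem, see \cite[\S7.1]{KL16}, \cite[\S2]{Shi18} and \cite[Appendix A]{DLLZ23}. It says that the pullback to $X_\infty$ of a v-vector bundle on $X$ descends, with its continuous Galois action, to a vector bundle on $X_m$ for $m\gg0$, and that morphisms descend after enlarging $m$. This has two consequences.
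\begin{enumerate}
\item[(i)] A morphism of v-vector bundles on $X$ that has the same rank at all classical points has constant rank.
\item[(ii)] Let $\sigma$ be a Galois element close to $1$ that fixes the roots of the $T_j$, with cyclotomic character $\chi(\sigma)\ne1$. It acts linearly on the descended bundle, and $\Theta=\log\sigma/\log\chi(\sigma)$ is a functorial endomorphism. On the $j$-th Tate twist of an analytic vector bundle, $\Theta=j$.
\end{enumerate}

Let $\nu$ be a maximal type occurring on $X$. Its locus is open. Over it, the $\Fil_j$ are analytic vector bundles by (V2), and $\Xi/\xi\Xi$ is an iterated extension of the $(\Fil_j/\Fil_{j-1})(j)$. Hence the characteristic polynomial of $\Theta$ on $\Xi/\xi\Xi$ has roots $\nu_1,\dots,\nu_n$ over this locus. By analytic continuation, the same holds on all of $X_m$.

We claim that every classical point $x$ has type $\nu$. We may enlarge $E$, pass to the connected component of $x$, which still surjects onto $X$, and rescale the chart. So assume that $x$ is $E$-rational and $T_j(x)=1$ for all $j$. The point above $x$ at which all roots of the $T_j$ equal $1$ is stable under $\sigma$. The fiber of $\Theta$ there is the Sen operator of $\Xi_x/\xi\Xi_x$. By (V5), its eigenvalues are the entries of the type of $x$. This proves the claim.

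Finally, rescale so that $\Xi\subset\Xi_0$, and put $\Xi_i=\Xi+\xi^i\Xi_0$. Suppose that $\Xi_i$ is a family of lattices. The cokernel of $\Xi/\xi\Xi\to\Xi_i/\xi\Xi_i$ has dimension $\#\{a:\nu'_a>i\}$ at a point of type $\nu'$. By (i), this number is constant. So the cokernel is a v-vector bundle, and $\Xi_{i+1}$ is again a family of lattices. By induction, all these numbers are constant, and they determine the type.
\end{proof}

Call a reduced closed subscheme $X\subset\cF_{\nu,E}$ \emph{horizontal} if the trivial connection maps $\Fil_i$ into $\Fil_{i+1}\otimes\Omega^1$ on a smooth dense open subset of $X$. For smooth $X$, the next lemma is also found in \cite{HK23}.

\begin{lemma}\label{lem:horizontal}
If $X$ is horizontal, then $\BB$ has a unique section over $X^\dia$, and this is a closed immersion $X^\dia\hookrightarrow\Gr_{\GL_n,E}$.
\end{lemma}

\begin{proof}
A map from a rigid space over $E$ to $\cF_\nu$ has at most one lift along $\BB$. Indeed, the equalizer of two lifts is closed and contains all classical points by (V5). Let $X'\to X$ be a resolution. By \cite[Theorem 7.6, Proposition 7.9]{Sch13}, the horizontal sections of $\Fil^0(\cO_{X'}^n\otimes\cO\mathbb B_{\mathrm{dR}})$ form a lattice inducing the given filtration. By uniqueness over $X'\times_XX'$, this lift descends along the v-cover $X'^\dia\to X^\dia$. The section is a closed immersion by (V1).
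\end{proof}

\begin{example}\label{ex:tangent}
Let $X\subset\bP^{n-1}_E$ be a smooth connected closed subvariety. Sending a point to the flag formed by its line and its affine tangent space embeds $X$ as a horizontal subvariety of a flag variety.
\end{example}

\subsection{Minuscule orbits}
For a cocharacter $\mu$ of $G_{\bar E}$, let $P_\mu$ be the subgroup of non-positive weights and $U_\mu$ the subgroup of positive weights. Let $\nu$ be the type of $\mu$ in $\GL_n$. The orbit $G/P_\mu\subset\cF_\nu$ depends only on the conjugacy class of $\mu$. It descends to the variety $\cF_{G,\mu}$ over the reflex field $E$. Likewise, the $L^+G$-orbit of $\mu(\xi)$ descends to $\Gr_{G,\mu}\subset\Gr_{G,E}$. For reductive $G$, the following is \cite[Proposition 19.4.2]{SW20}.

\begin{proposition}\label{prop:orbit}
Let $\mu$ be minuscule. Then $\BB$ induces $\Gr_{G,\mu}\cong\cF_{G,\mu}^\dia$. The closure $X$ of $\cF_{G,\mu}$ in $\cF_{\nu,E}$ is horizontal, and $X^\dia\cap\Gr_{G,E}=\Gr_{G,\mu}$.
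\end{proposition}

\begin{proof}
The group $U_\mu$ is a vector group of weight $1$. An element in the kernel of $G(B^+(R))\to G(R)$ lies in the open cell $U_\mu P_\mu$, and its $U_\mu$-component is divisible by $\xi$. So it fixes $\mu(\xi)\Xi_0$, as does $P_\mu(B^+(R))$. The stabilizer is therefore the preimage of $P_\mu^\dia$, which gives the first claim. Since $\Lie G$ maps $\Fil_i$ into $\Fil_{i+1}$, the variety $X$ is horizontal. By uniqueness of lifts, $X^\dia$ contains $\Gr_{G,\mu}$ as a dense open subsheaf.

It follows that $X^\dia\subset\Gr'$, so $X^\dia\cap\Gr_{G,E}$ is open in $X^\dia$. It suffices to show that its classical points $x$ lie in $\cF_{G,\mu}$. Such a point defines an exact tensor functor from representations of $G$ to Galois stable lattices. By (V5), this is a filtration on the fiber functor whose associated graded is exact. It is split by a cocharacter $\lambda$ of $G_{\bar E}$, see \cite{Zie15}, so $x=\lambda(\xi)$.

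Let $G'$ be the maximal reductive quotient of $G$. Then $\Gr_{G',\mu}$ is proper, hence closed. By density, it contains the image of $x$. So $\lambda$ and $\mu$ are conjugate in $G'$, and therefore in $G$ by conjugacy of maximal tori. Hence $x\in\cF_{G,\mu}$.
\end{proof}

\section{Descent to projective models}\label{sec:descent}
This section involves only schemes. Fix a reduced projective $E$-scheme $X$. A \emph{model} is a flat projective $O_E$-scheme with generic fiber $X$. The models form a cofiltered system. The blowups of any one of them along ideals containing a power of $\pi$ are cofinal \cite[Tag 081T]{Sta}.

\subsection{Valuation rings}
A \emph{test ring} is a $\pi$-adically complete valuation ring $V$ over $O_E$ such that $V[1/\pi]$ is an algebraically closed field. We use the following remark repeatedly.
\begin{itemize}
\item[$(\dagger)$] If $D$ is a $\pi$-torsion free $O_E$-algebra and $\fp\ni\pi$ is a prime, then there is a map from $D$ to a test ring under which the closed point goes to $\fp$.
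\end{itemize}
Indeed, a minimal prime $\fq\subset\fp$ does not contain $\pi$. Dominate $(D/\fq)_\fp$ by a valuation ring, divide by $\bigcap_m(\pi^m)$, extend to an algebraic closure, and complete.

A \emph{test point} $x\in X(V[1/\pi])$ extends to $\Spec V\to\cX$ for every model $\cX$. The images of the closed point define its \emph{center} in the Zariski--Riemann space
\begin{equation}
\langle X\rangle=\varprojlim_\cX|\cX_s|.
\end{equation}
This space is quasi-compact, and it surjects onto each $|\cX_s|$ by $(\dagger)$.

For $z\in\langle X\rangle$, put $\cO_z=\varinjlim_\cX\cO_{\cX,z}$ and $J_z=\bigcap_m\pi^m\cO_z$. By blowing up, every finitely generated ideal of the local ring $\cO_z$ that contains a power of $\pi$ is principal. Hence every element outside $J_z$ divides a power of $\pi$, and of two such elements one divides the other. So $\cO_z/J_z$ is a valuation ring. Extending it to an algebraic closure and completing, we get a test ring $V_z$ and a test point $x_z$ with center $z$. The value group of $V_z$ is the divisible hull of that of $\cO_z/J_z$.

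\begin{lemma}\label{lem:amalg}
Let $x_i\in X(V_i[1/\pi])$, $i=1,2$, be test points with the same center $z$. Let $\fp$ be a prime of $V_1\otimes_{\cO_z}V_2$ above both maximal ideals. Then there is a map from $V_1\otimes_{\cO_z}V_2$ to a test ring $V$ under which the closed point goes to $\fp$. In particular, $x_1$ and $x_2$ become equal after faithfully flat extensions $V_i\to V$.
\end{lemma}

\begin{proof}
The local maps $\cO_z\to V_i$ have kernel $J_z$, so $V_2$ is flat over $\cO_z/J_z$. Hence the tensor product is flat over $V_1$, and $(\dagger)$ applies.
\end{proof}

We put
\begin{equation}
S=\prod_{z\in\langle X\rangle}V_z,\qquad R=S[1/\pi],\qquad\bar S=(S/\pi)_{\mathrm{red}},
\end{equation}
and similarly $\bar V=(V/\pi)_{\mathrm{red}}$. The pair $(R,S)$ is affinoid perfectoid, and $\bar S$ is perfect. Finitely generated ideals of $S$ are principal, and invertible $S$-modules are free. Using homogeneous coordinates, the $x_z$ assemble to compatible maps $\psi\colon\Spec S\to\cX$ for all models.

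\begin{lemma}\label{lem:cover}
The map $\Spec\bar S\to\cX_s$ is a v-cover of schemes: every map $\Spec W\to\cX_s$ from a valuation ring lifts after an extension of $W$.
\end{lemma}

\begin{proof}
Let $y$ be the image of the generic point. By $(\dagger)$, there is a test ring $V_1$ and a map $\Spec V_1\to\cX$ sending the closed point to $y$. After extending $W$, we may assume that its fraction field contains the residue field $\kappa_1$ of $V_1$, compatibly with $\kappa(y)$. The preimage $V\subset V_1$ of $W\cap\kappa_1$ is a test ring with the same fraction field. By separatedness, the given map is the composite $\Spec W\to\Spec V\to\cX$.

Let $z$ be the center of this test point. Lemma~\ref{lem:amalg} gives faithfully flat maps $V\to V'\leftarrow V_z$ over $\cX$. The faithfully flat $W$-algebra $V'\otimes_VW$ maps to a valuation ring $W'$ extending $W$. Then $S\to V_z\to W'$ is the required lift.
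\end{proof}

\subsection{Descent}
Call two maps $a,b\colon S\to V$ to a test ring \emph{related} if they induce the same test point of $X$.

\begin{definition}
An object over $S$ or $\bar S$ is \emph{invariant} if its pullbacks along any two related maps agree. We apply this to open subsets of $\Spec\bar S$, to morphisms out of $\Spec\bar S$, and to integral structures on a line bundle $L$ on $X$. By the latter, we mean invertible $S$-submodules $\Lambda$ of the $R$-module $\psi^*L$ with $\Lambda[1/\pi]=\psi^*L$.
\end{definition}

\begin{proposition}\label{prop:descent}
The following hold.
\begin{enumerate}
\item An invariant quasi-compact open subset $U\subset\Spec\bar S$ is the preimage of an open subset of $\cX_s$, for some model $\cX$.
\item Let $P$ be the perfection of a separated $k_E$-scheme of finite type. An invariant $k_E$-morphism $\varphi\colon\Spec\bar S\to P$ factors through $\cX_s^\perf$, for some model $\cX$.
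\item Let $\Lambda$ be an invariant integral structure on an ample line bundle $L$. There are $m\ge1$, a model $\cX$, and a line bundle $\cL$ on $\cX$ extending $L^m$ with $\psi^*\cL=\Lambda^m$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the closed subsets $R_\cX=|\Spec\bar S\times_\cX\Spec\bar S|$ of $\Spec(\bar S\otimes_{k_E}\bar S)$. We claim that every $\fp\in\bigcap_\cX R_\cX$ is the image of the closed point of some $\Spec\bar V$ under a pair of related maps.

By $(\dagger)$, choose maps $S\to V_i$ under which the closed points go to the two projections of $\fp$. The resulting test points have the same center $z$, and the two maps $\cO_z\to\kappa(\fp)$ agree. Choose an extension $\kappa$ of $\kappa(\fp)$ into which the residue fields of both $V_i$ embed, compatibly with the maps from $S$. Applying Lemma~\ref{lem:amalg} to the kernel of $V_1\otimes_{\cO_z}V_2\to\kappa$ proves the claim.

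In case (1), let $\Delta=\pr_1^{-1}(U)\setminus\pr_2^{-1}(U)$. In case (2), let $\Delta$ be the preimage under $\varphi\times\varphi$ of the complement of the diagonal. In both cases $\Delta$ is constructible, and it misses $\bigcap_\cX R_\cX$ by the claim. By compactness of the constructible topology, it misses some $R_\cX$. Thus $U$ is saturated for $\Spec\bar S\to\cX_s$, respectively $\varphi\circ\pr_1=\varphi\circ\pr_2$ on the reduced scheme $\Spec\bar S\times_{\cX_s^\perf}\Spec\bar S$. Now v-covers are topological quotient maps, and the structure sheaf is a v-sheaf on perfect schemes \cite[Theorem 4.1]{BS17}. So (1) and (2) follow from Lemma~\ref{lem:cover}.

For (3), we may replace $L$ by a power and assume that it extends to a line bundle $\cL_0$ on some model. After rescaling $\cL_0$ by a power of $\pi$, we have $\Lambda=f\cdot\psi^*\cL_0$ with $f\in S$ dividing a power of $\pi$. Fix $z\in\langle X\rangle$. By the description of the value group, $f^{m_z}V_z=g_zV_z$ for some $m_z\ge1$ and $g_z\in\cO_z$. Extending $(g_z)$ to a coherent ideal and blowing it up, we find an invertible ideal $\cI_z$ on some model that contains a power of $\pi$ and is generated by $g_z$ at $z$.

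Let $U_z\subset\Spec\bar S$ be the locus where the ideals $f^{m_z}S$ and $\psi^*\cI_z$ have the same stalk. Write them as $(hu)$ and $(hv)$, where $h$ generates their sum. Then $U_z$ is the locus where $uv$ is invertible, so it is a quasi-compact open subset. It is invariant because $\Lambda$ is, and it contains the closed point of $\Spec V_z$. By (1), it comes from an open neighborhood of $z$ on some model.

Finitely many of these neighborhoods cover $\langle X\rangle$. Passing to a common model $\cX$ and to powers of the ideals, we get an integer $m$, an open cover $\cX_s=\bigcup_jU_j$ and invertible ideals $\cI_j$ with $\psi^*\cI_j=f^mS$ above $U_j$. After blowing up the ideals $\cI_j+\cI_l$, we may assume that locally one of $\cI_j,\cI_l$ contains the other. At a point of $U_j\cap U_l$, the ratio of local generators becomes a unit on $\Spec\bar S$, so it is a unit. Hence the $\cI_j$ glue, together with the unit ideal on $X$, to an invertible ideal $\cI$ with $\psi^*\cI=f^mS$. Take $\cL=\cI\otimes\cL_0^m$.
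\end{proof}

\subsection{Contraction}

\begin{proposition}\label{prop:contract}
Let $\cL$ be a line bundle on a model $\cX$ whose generic fiber $L$ is ample. Let $P$ be the perfection of a projective $k_E$-scheme, with an ample line bundle $\cA$. Let $\varphi\colon\cX_s^\perf\to P$ be a $k_E$-morphism with $\varphi^*\cA\cong\cL|_{\cX_s^\perf}$. After replacing $\cX$ by a model dominating it, there is a morphism of models $\cX\to\cY$ such that $\varphi$ factors through a closed immersion $\cY_s^\perf\hookrightarrow P$.
\end{proposition}

\begin{proof}
Embed $P$ into $(\bP^r_{k_E})^\perf$ by a power of $\cA$. A high $p$-power of any section of a power of $\cL$ on $\cX_s^\perf$ comes from $\cX_s$, and raising the coordinates to the $p$-th power is an automorphism of $(\bP^r_{k_E})^\perf$. So, after replacing $\cL$ by a power and adjusting the embedding, $\varphi$ is the perfection of the map given by sections $s_0,\dots,s_r$ generating $\cL|_{\cX_s}$. We may also assume that $L$ is very ample.

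Let $\cX_0$ be the closure of $X$ in the projective space defined by $L$. Replace $\cX$ by a blowup of $\cX_0$ that dominates it. Then $\cX$ carries an ample line bundle $\cH$ with generic fiber $L^d$ for some $d\ge1$. After scaling this identification by a power of $\pi$, we have $\cH=\cL^d(-D)$ for an effective Cartier divisor $D$ with $\cX_s\subset D$ and $|D|=|\cX_s|$.

The line bundle $\cL|_{\cX_s}$ is nef. By Fujita's vanishing theorem \cite{Fuj83}, there is $m\ge1$ such that $H^1(\cX_s,\cH^m\otimes\cL^j)=0$ for all $j\ge0$. By flatness and Nakayama's lemma, the same vanishing holds on $\cX$. Hence
\begin{equation}
H^0(\cX,\cL^q)\longrightarrow H^0(mD,\cL^q)
\end{equation}
is surjective for all $q\ge dm$. Take $q$ to be a large power of $p$. Then functions on $mD$ that agree on $\cX_s$ have the same $q$-th power. So the $q$-th powers of local lifts of $s_i$ glue on $mD$, and $s_i^q$ lifts to a section $\tilde s_i\in H^0(\cX,\cL^q)$.

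By properness, the $\tilde s_i$ generate $\cL^q$. Let $u_0,\dots,u_l$ be a basis of $H^0(\cX,\cL^q)$, and consider
\begin{equation}
[\tilde s_0:\dots:\tilde s_r:\pi u_0:\dots:\pi u_l]\colon\cX\longrightarrow\bP^{r+l+1}_{O_E}.
\end{equation}
This is a closed immersion on $X$, so its schematic image $\cY$ is a model. On $\cX_s$, it equals $[s_0^q:\dots:s_r^q:0:\dots:0]$. As $\cX\to\cY$ is surjective, $\cY_s^\perf$ is identified with the image of $\varphi$.
\end{proof}

\section{Representability of closures}\label{sec:rep}
In this section, we prove Theorems~\ref{thm:A} and~\ref{thm:B}.

\subsection{The general linear group}
We begin by extending lattices over test rings.

\begin{lemma}\label{lem:lattice}
Let $V$ be a test ring with fraction field $K$, and put $A=A(V)$. Every lattice $\Xi\subset B(K)^n$ is generated by a unique $A$-module of the form $M(\Xi)=hA^n$ with $h\in\GL_n(A[1/\xi])$. If $\xi\Xi\subset\Xi'\subset\Xi$, then $M(\Xi')\subset M(\Xi)$ and the quotient is a finite free $V$-module. The formation of $M(\Xi)$ commutes with maps of test rings.
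\end{lemma}

\begin{proof}
As $A/\xi=V$ injects into $B^+(K)/\xi=K$, we have $A[1/\xi]\cap B^+(K)=A$. So necessarily $M(\Xi)=\Xi\cap A[1/\xi]^n$. This gives uniqueness, and hence the last claim.

Suppose that $M(\Xi)$ exists and $\xi\Xi\subset\Xi'\subset\Xi$. The image of $M(\Xi)/\xi\cong V^n$ in $\Xi/\Xi'$ is finitely generated and torsion free, hence free. So $M(\Xi)$ has a basis $e_1,\dots,e_n$ such that $e_1,\dots,e_d$ map to a basis of $\Xi/\Xi'$ and the others map to zero. Then $\xi e_1,\dots,\xi e_d,e_{d+1},\dots,e_n$ is a basis of $M(\Xi')$. Every lattice is reached from some $\xi^{-m}\Xi_0$ in finitely many such steps.
\end{proof}

\begin{theorem}\label{thm:GLn}
Let $X$ be a seminormal projective $E$-scheme with a closed immersion $f\colon X^\dia\hookrightarrow\Gr_{\GL_n,E}$. There is a weakly normal model $\cY$ of $X$ such that $f$ extends to a closed immersion $\cY^\dia\hookrightarrow\Gr_{\GL_n,O_E}$. On the special fiber, this is induced by a closed immersion $\iota\colon\cY_s^\perf\hookrightarrow\Fl_{\GL_n,k_E}$, which sends the reduction of $x\in X(C)$ to the lattice $M(f(x))\otimes_{A(O_C)}\breve O$.
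\end{theorem}

\begin{proof}
Multiplication by the ideal $(\xi)$ is an automorphism of $\Gr_{\GL_n}$. So we may assume that the family $\Xi$ given by $f$ satisfies $\xi^N\Xi_0\subset\Xi\subset\Xi_0$. By Proposition~\ref{prop:rigid}, its type is locally constant and
\begin{equation}
L=\bigotimes_{i=0}^{N-1}\det(\cO_X^n/\Fil_i)
\end{equation}
is ample on $X$. The $\Xi_i=\Xi+\xi^i\Xi_0$ are families of lattices on $X^\dia$, as one checks on the orbits $\Gr^\circ_\nu$ by equivariance. We have $\Xi_N=\Xi$.

\smallskip
\emph{Step 1: lattices over $S$.} We use the notation of Section~\ref{sec:descent}. Since $A(S)=\prod_zA(V_z)$, the modules
\begin{equation}
M_i=\prod_{z\in\langle X\rangle}M(\Xi_i(x_z))\subset A(S)^n
\end{equation}
are free of rank $n$ and contain $\xi^iA(S)^n$. The $M_i/M_{i+1}$ are finite projective $S$-modules.

The lattice $M_i\otimes B^+(R)$ and the pullback of $\Xi_i$ to $\Spa(R,S)$ agree over every $K_z=V_z[1/\pi]$. Now $R\to\prod_zK_z$ is injective, hence so is $B(R)/B^+(R)\to\prod_zB(K_z)/B^+(K_z)$. Therefore the two lattices are equal. By Lemma~\ref{lem:lattice}, every map $a\colon S\to V$ to a test ring, with test point $x$, satisfies
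\begin{equation}\label{eq:inv}
a^*M_i=M(\Xi_i(x)).
\end{equation}
The module $M_N$ defines a map $h\colon\Spd S\to\Gr_{\GL_n,O_E}$. Its generic fiber is induced by $f$. Its special fiber is induced by the map $\varphi\colon\Spec\bar S\to\Fl_{\le N,k_E}$ classifying $M_N\otimes W_O(\bar S)$.

\smallskip
\emph{Step 2: the determinant.} Let $I=(\xi)\subset A(S)$ and put
\begin{equation}
\Lambda_i=(M_i/M_{i+1})\otimes_S(I/I^2)^{\otimes-i},\qquad\Lambda=\bigotimes_{i=0}^{N-1}\det\Lambda_i.
\end{equation}
The inclusion $I^iA(S)^n\subset M_i$ induces a map $S^n\to\Lambda_i$. At each geometric point of $\Spa(R,S)$, this map is surjective with kernel $\Fil_i$, by \eqref{eq:BB}. Since $R$ is reduced, it identifies $\Lambda_i[1/\pi]$ with $\psi^*(\cO_X^n/\Fil_i)$. So $\Lambda$ is an integral structure on $L$. It is invariant by \eqref{eq:inv}. Proposition~\ref{prop:descent}(3) gives a line bundle $\cL$ on a model $\cX$ with $\psi^*\cL=\Lambda^m$.

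Over $\bar S$, the module $I/I^2$ becomes $(\pi)/(\pi^2)$, which is trivialized by $\pi$. So (V3) gives an isomorphism
\begin{equation}\label{eq:iso}
\psi^*\cL\otimes_S\bar S=\Lambda^m\otimes_S\bar S\cong\varphi^*\cL_{\det}^m.
\end{equation}
The triple formed by $\psi$, $\varphi$ and \eqref{eq:iso} is a map from $\Spec\bar S$ to the perfect scheme of isomorphisms between $\pr_1^*\cL$ and $\pr_2^*\cL_{\det}^m$ over $\cX_s^\perf\times\Fl_{\le N,k_E}$. This map is invariant by \eqref{eq:inv} and the functoriality in (V3). By Proposition~\ref{prop:descent}(2), after passing to a larger model, $\varphi$ descends to $\cX_s^\perf$ and pulls $\cL^m_{\det}$ back to $\cL$. Proposition~\ref{prop:contract} now yields a model $\cY$ and a closed immersion $\iota\colon\cY_s^\perf\hookrightarrow\Fl_{\le N,k_E}$ with $\varphi=\iota\circ\psi$.

\smallskip
\emph{Step 3: comparison of v-sheaves.} Consider the map $u\colon\Spd S\to\cY^\dia$ induced by $\psi$. It is quasi-compact because $\Spd S\to\Spd O_E$ is, see \cite[Lemma 2.26]{Gle20}. It is surjective on points by Lemma~\ref{lem:amalg} in characteristic $0$ and by Lemma~\ref{lem:cover} in characteristic $p$. So it is a surjection of v-sheaves.

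We have $h=f\circ u$ on the generic fiber and $h=\iota^\dia\circ u$ on the special fiber, where $f$ and $\iota^\dia$ are monomorphisms. Hence the equivalence relations on $\Spd S$ defined by $u$ and $h$ have the same geometric points. Both are closed in $\Spd S\times_{\Spd O_E}\Spd S$, so they coincide by (V1). Thus $h$ factors through a monomorphism $\cY^\dia\to\Gr_{\GL_n,O_E}$, which is a closed immersion by (V1).

The formula for reductions holds for the points $x_z$ by construction. It follows for all test points from Lemmas~\ref{lem:amalg} and~\ref{lem:lattice}. Finally, replacing $\cY$ by its weak normalization changes none of $X$, $\cY_s^\perf$ and $\cY^\dia$.
\end{proof}

\subsection{Smooth affine groups}
We return to $\cG$ and the embedding of (V4). Let $Z\subset\Gr_{G,E}$ be either $\Gr_{G,\mu}$ for minuscule $\mu$, or a sub-v-sheaf representable by a proper rigid space. By Propositions~\ref{prop:rigid} and~\ref{prop:orbit}, there are a seminormal projective $E$-scheme $X$, a closed immersion $X^\dia\hookrightarrow\Gr_{\GL_n,E}$ and a dense open subscheme $X^\circ\subset X$ with
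\begin{equation}
Z=(X^\circ)^\dia=X^\dia\cap\Gr_{G,E}.
\end{equation}
We have $X^\circ=\cF_{G,\mu}$ in the first case and $X^\circ=X$ in the second.

\begin{theorem}\label{thm:main}
There is a flat, quasi-projective and weakly normal $O_E$-scheme $\cM$ with generic fiber $X^\circ$ such that $(X^\circ)^\dia=Z$ extends to a closed immersion $\cM^\dia\hookrightarrow\Gr_{\cG,O_E}$. It is unique up to a unique isomorphism inducing the identity on $X^\circ$. The image of $\cM^\dia$ is the v-closure of $Z$, and $\cM$ is projective if $\cG$ is parahoric.
\end{theorem}

For uniqueness, we need a criterion for extending morphisms. Its proof is the graph argument that also underlies \cite[Theorem 2.16]{AGLR22}.

\begin{lemma}\label{lem:extend}
Let $\cU$ be a flat, weakly normal $O_E$-scheme of finite type, let $\cM$ be a quasi-projective $O_E$-scheme, and let $\alpha\colon\cU_E\to\cM_E$ be a morphism. Assume that $\alpha$ maps $\cU(O_{\bar E})$ into $\cM(O_{\bar E})$, and that the reduction of $\alpha(x)$ depends only on the reduction of $x$. Then $\alpha$ extends uniquely to $\cU\to\cM$.
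\end{lemma}

\begin{proof}
Let $\overline\cM$ be a projective closure of $\cM$, and let $\Gamma\subset\cU\times\overline\cM$ be the reduced closure of the graph. By flatness, every $\bar k$-point of $\Gamma$ lifts to an $O_{\bar E}$-point, necessarily of the form $(x,\alpha(x))$. So $\Gamma\subset\cU\times\cM$, and $\Gamma(\bar k)\to\cU(\bar k)$ is injective. Thus $\Gamma\to\cU$ is proper, birational and universally injective. It is an isomorphism by weak normality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cY$ be given by Theorem~\ref{thm:GLn}. By (V2), $|Z|$ is dense in $|\cY^\dia|$. So $\cY^\dia\subset\Gr'$, and $\cY^\dia\cap\Gr_{\cG,O_E}$ is open in $\cY^\dia$ and closed in $\Gr_{\cG,O_E}$. It contains $Z$ as a dense subset, so it is the v-closure of $Z$ by (V1).

By (V4), the set $\cY_s\setminus\iota^{-1}(\Fl_\cG)$ is Zariski closed. Let $\partial\subset\cY$ be the closure of $X\setminus X^\circ$, and let $\cM\subset\cY$ be the complement of the union of these two closed subsets. The open subsheaf $\cY^\dia\cap\Gr_{\cG,O_E}$ misses the generic fiber of $\partial^\dia$, hence all of $\partial^\dia$ by (V2). Therefore it has the same geometric points as $\cM^\dia$, and the two open subsheaves are equal. If $\cG$ is parahoric, then $\Gr_\cG$ is closed in $\Gr_{\GL_n}$ by (V1) and (V3), so $\cM=\cY$.

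Now let $\cM'$ be any scheme as in the statement. Let $E'/E$ be finite and $x\in X^\circ(E')$. Since $\Spd E'$ is dense in $\Spd O_{E'}$, a map from it to a separated v-sheaf has at most one extension. Moreover, an extension of $x$ to $\Gr_{\cG,O_E}$ factors through the closed subsheaf $\cM'^\dia$. Compare this with the extension of $x$ to a projective closure of $\cM'$. We see that $x\in\cM'(O_{E'})$ if and only if $x$ extends to $\Spd O_{E'}\to\Gr_{\cG,O_E}$. Two such points have the same reduction if and only if their extensions agree on $\Spd k_{E'}$. Neither condition involves $\cM'$. So Lemma~\ref{lem:extend} extends the identity of $X^\circ$ in both directions.
\end{proof}

\subsection{Integral points and the group action}
Put $A=A(O_C)$ and take $\xi=\pi-[\pi^\flat]$. The map $A\to\breve O$ sends $\xi$ to $\pi$, and we denote by $g\mapsto\bar g$ the induced map from $A[1/\xi]$-points to $\breve F$-points. We embed $\breve O[\![u]\!]$ into $A$ by $u\mapsto[\pi^\flat]$. Both rings are strictly henselian.

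\begin{lemma}\label{lem:points}
A point $x\in X^\circ(C)$ lies in $\cM(O_C)$ if and only if it is represented by some $g\in\cG(A[1/\xi])$. Its reduction is then the class of $\bar g$ in $\Fl_\cG(\bar k)$. If $E=F$ and $x\in\cM(\breve O)$, one can take $g\in\cG(\breve O[\![u]\!][1/\xi])$.
\end{lemma}

\begin{proof}
If $g$ represents $x$, then $M(f(x))=gA^n$. By Theorem~\ref{thm:GLn}, the reduction of $x$ is the class of $\bar g$. It lies in $\Fl_\cG$, so $x\in\cM(O_C)$.

Conversely, let $x\in\cM(O_C)$ and write $M(f(x))=hA^n$. Then $h^{-1}e$ lies in $\bar Q(A[1/\xi])\cap\bar Q(B^+(C))=\bar Q(A)$. Its image in $\bar Q(\breve O)$ lies in $Q(\breve O)$, so $h^{-1}e\in Q(A)$ because $A$ is local. Since $\GL_n\to Q$ is smooth and surjective, $h^{-1}e=h'e$ for some $h'\in\GL_n(A)$. Take $g=hh'$.

If $x\in\cM(\breve O)$, then by (V5) we can choose $h\in\GL_n(\breve O)\nu(\xi)$. The same argument then works with $\breve O[\![u]\!]$ in place of $A$.
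\end{proof}

For $Z=\Gr_{G,\mu}$, we write $\cM^\sch_{\cG,\mu}$ for $\cM$.

\begin{proposition}\label{prop:action}
The action of $G_E$ on $\cF_{G,\mu}$ extends uniquely to an action of $\cG_{O_E}$ on $\cM^\sch_{\cG,\mu}$. The closed immersion into $\Gr_{\cG,O_E}$ is equivariant along $L^+\cG\to\cG^\dia$.
\end{proposition}

\begin{proof}
Let $\gamma\in\cG(O_C)$, and let $x\in\cM(O_C)$ be represented by $g$ as in Lemma~\ref{lem:points}. Let $\delta\in\cG(\breve O)$ be any element with the same image in $\cG(\bar k)$ as $\gamma$. The henselian local ring $A$ surjects onto $O_C\times_{\bar k}\breve O$. By smoothness, some $\tilde\gamma\in\cG(A)$ lifts both $\gamma$ and $\delta$. Then $\tilde\gamma g$ represents $\gamma x$. Hence $\gamma x$ lies in $\cM(O_C)$, and its reduction is $\delta$ applied to the reduction of $x$.

The scheme $\cG_{O_E}\times\cM$ is smooth over $\cM$, hence weakly normal \cite{Man80}. So the action extends by Lemma~\ref{lem:extend}. Equivariance holds on the generic fiber by Proposition~\ref{prop:orbit}. On the special fiber, it is an equality of maps of perfect schemes, which we have just checked on $\bar k$-points. We conclude by (V1).
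\end{proof}

\section{Singularities beyond parahoric level}\label{sec:sing}
In this section, we prove Theorem~\ref{thm:C}. From now on, $G=\GL_n$, $\mu=(1^r,0^{n-r})$ and $E=F$. The auxiliary embedding of (V4) plays no further role.

\subsection{Unit groups of orders}
Let $\fa\subset\Mat_n(k)$ be a subalgebra, and let $\fO\subset\Mat_n(O)$ be its preimage. The unit group scheme $\cG$ of $\fO$ is a smooth affine model of $\GL_n$. If $\fa$ contains the diagonal matrices, then $\fO$ is the ring of endomorphisms preserving each of the lattices $\fO e_1,\dots,\fO e_n$. These form a set $\Omega$ of vertices in the standard extended apartment, and $\cG=\cG_\Omega$.

Put $\cM=\cM^\sch_{\cG,\mu}$. Working over $\bar k$, let $\cT_\fa\subset\fa\times\fa\times\bA^1$ be the closure of the locus of triples $(\alpha,\beta,t)$ with $\alpha\beta=t\ne0$. Define
\begin{align}
\cT_r&=\{(\alpha,\beta)\in\Mat_n^2:\alpha\beta=\beta\alpha=0,\ \rk\alpha=n-r,\ \rk\beta=r\},\\
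\cT_{\fa,r}&=\{(\alpha,\beta)\in\cT_r:(\alpha,\beta,0)\in\cT_\fa\},
\end{align}
with their reduced structures. The second is closed in $\cT_r$ and open in the reduced fiber $t=0$ of $\cT_\fa$. Let $\sK=\GL_n(\breve O)$, with principal congruence subgroup $\sK_1\subset\cG(\breve O)$, and consider
\begin{equation}
q\colon\sK\mu(\pi)\sK\longrightarrow\cT_r(\bar k),\qquad g\longmapsto(g,\pi g^{-1})\bmod\pi.
\end{equation}

\begin{lemma}\label{lem:matrix}
We have $\cM(\bar k)=q^{-1}(\cT_{\fa,r})/\cG(\breve O)$. For $g\in q^{-1}(\cT_{\fa,r})$, the pointed schemes $(\cM_{\bar k},g)$ and $(\cT_{\fa,r},q(g))$ are equivalent. A point that lifts to $\cM(\breve O)$ has a representative $g$ such that $(q(g),0)$ lifts to a $\bar k[\![u]\!]$-point of $\cT_\fa$ with $t=-u$.
\end{lemma}

\begin{proof}
The map $q$ is equivariant for $\sK\times\sK$, which acts transitively on both sides. Its fibers are the $\sK_1\times\sK_1$-orbits. Indeed, if $q(g)=q(\mu(\pi))$, then row and column operations in $\sK_1$ make $g$ block diagonal, and the equality then forces $g\in\mu(\pi)\sK_1$.

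By flatness and Lemma~\ref{lem:points}, every point of $\cM(\bar k)$ has the form $\bar g$ for some $g\in\cG(A[1/\xi])$ of type $\mu$. Since $A[1/\xi]\cap B^+(C)=A$, the matrices $g$ and $\xi g^{-1}$ have entries in $A$, and $\det g\in\xi^rA^\times$. So $\bar g\in\sK\mu(\pi)\sK$. Reducing $(g,\xi g^{-1},\xi)$ modulo $\pi$ gives an $O_C^\flat$-point of $\cT_\fa$ that specializes to $(q(\bar g),0)$. This proves one inclusion. The same argument over $\breve O[\![u]\!]$ proves the last claim.

Conversely, let $g_0\in q^{-1}(\cT_{\fa,r})$. Choosing a curve in $\cT_\fa$ through $(q(g_0),0)$, we lift this point to an $O_C^\flat$-point $(\alpha,\beta,t)$ with $t=-\pi^\flat$. By the rank conditions, $\alpha=h_1\mu(t)h_2$ with $h_i\in\GL_n(O_C^\flat)$. Lift the $h_i$ to $\tilde h_i\in\GL_n(A)$ and put $g=\tilde h_1\mu(\xi)\tilde h_2$. Both $g$ and $g^{-1}$ reduce modulo $\pi$ into $\fa\otimes C^\flat$, so $g\in\cG(A[1/\xi])$. Thus $\bar g$ defines a point of $\cM(\bar k)$, and $q(\bar g)=q(g_0)$. Since $\cM(\bar k)$ is stable under $\sK_1$, it contains the class of $g_0$.

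Finally, regard $\sK\mu(\pi)\sK/\sK_1$ as a perfect variety. The map from it to $\cT_r^\perf$ is an equivariant map between homogeneous spaces of a perfect algebraic group. So it is the perfection of a smooth morphism, see \cite[Lemma A.26, Proposition A.32]{Zhu17}. The preimage of $\cT_{\fa,r}^\perf$ is a torsor over $\cM_{\bar k}^\perf$ under the perfection of $\fa^\times$. This gives the equivalence.
\end{proof}

\begin{example}\label{ex:empty}
If $\fa$ consists of the scalars and $0<r<n$, then $\cT_{\fa,r}$ is empty. So $\cM$ has empty special fiber and is not proper.
\end{example}

\subsection{Normal cones}
An \emph{incidence scheme} parametrizes finitely many distinct points $p_j$ and distinct lines $\ell_i$ in $\bP^2$, where $p_1,\dots,p_4$ is the standard frame and each pair $(\ell_i,p_j)$ is prescribed to be incident or not. Mn\"ev--Sturmfels universality, in the form of \cite{LV12}, states that every closed point of a scheme of finite type over $\mathbb Z$ lies in the image of a smooth morphism from an incidence scheme.

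\begin{theorem}\label{thm:cones}
Let $\gamma$ be an $\bar\bF_p$-point of the normal cone $\cC_Y$ of a closed subscheme $Y\subset\bA^m_{\bF_p}$. There are $n=2r$, an algebra $\fa$ of upper triangular matrices containing the diagonal ones, and $\eta\in\cM(\bar k)$ such that $(\cM_{\bar k},\eta)$ is equivalent to $(\cC_{Y,\bar k},\gamma)$. Moreover, $\cM_{\bar k}$ is generically non-reduced along every irreducible component through $\eta$.
\end{theorem}

\begin{proof}
\emph{Step 1: a variety of complexes.} Choose a point of an incidence scheme $\mathsf I$, smooth over $Y$, that lies above the image of $\gamma$. Add four general lines, which replaces $\mathsf I$ by a scheme smooth over it. We then have $n_1\ge4$ lines spanning the dual plane and $n_2\ge4$ points. Let $\cE$ be the set of non-incident pairs $(i,j)$, and put
\begin{equation}
n_3=n_1+n_2-6,\qquad r=n_1+n_2-3,\qquad n=n_1+n_2+n_3=2r.
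\end{equation}
Let $H$ be the variety of pairs $(x,y)$, where $x$ is an $n_1\times n_2$ matrix of rank $\ge3$ whose non-zero entries are exactly those in $\cE$, and $y$ is an $n_2\times n_3$ matrix of rank $\ge n_2-3$ without zero entries. It is open in an affine space. Let $\Sigma\subset H$ be the closed subscheme $xy=0$.

Over $\Sigma$, the matrix $x$ has constant rank $3$, and $y$ surjects onto the vector bundle $\ker x$. So $\Sigma$ is open in a vector bundle over the scheme $\Sigma'$ of matrices with support $\cE$ and constant rank $3$. Our configuration defines the point $x=(\ell_i(p_j))$ of $\Sigma'$. The scheme of factorizations through a three-dimensional space is a $\GL_3$-torsor over $\Sigma'$. Near our configuration, it is also a torus torsor over $\mathrm{PGL}_3\times\mathsf I$. Every $p_j$ lies in the span of the others, so $\ker x$ lies in no coordinate hyperplane, and $x$ lifts to $\Sigma$.

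Thus $\Sigma$ and $Y_{\bar k}$ are linked by smooth morphisms at the points in question. Up to smooth morphisms, the normal cone does not depend on the smooth ambient space and is unchanged by smooth pullback \cite[\S3]{BF97}. Hence some point $\gamma'$ of the normal cone $\cC_\Sigma$ of $\Sigma\subset H$ is equivalent to $\gamma$.

\smallskip
\emph{Step 2: the algebra.} Let $\fa$ consist of the block upper triangular matrices, with blocks of sizes $n_1,n_2,n_3$, whose diagonal blocks are diagonal and whose $(1,2)$-block is supported in $\cE$. A point of $\cT_\fa$ with $t\ne0$ can be written uniquely as
\begin{equation}\label{eq:coords}
\alpha=\tau\begin{pmatrix}c&x&z\\0&c'&y\\0&0&c\end{pmatrix},\qquad
\beta=\begin{pmatrix}c'&-x&z'\\0&c&-y\\0&0&c'\end{pmatrix}\tau^{-1},\qquad t=cc'.
\end{equation}
Here $c,c'$ are non-zero scalars, $\tau$ is an invertible diagonal matrix with $\tau_1=1$, and
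\begin{equation}\label{eq:rel}
cz'+c'z=xy.
\end{equation}
Let $\cT^\circ\subset\cT_\fa$ be the open subset where $\alpha_{ij}$ and $\beta_{ij}$ are non-zero for all positions $(i,j)$ in $\cE$ or in the $(2,3)$-block. For these positions, $\alpha_{ij}/\beta_{ij}=-\tau_i\tau_j$. They form the edges of a connected graph on $\{1,\dots,n\}$, so all $\tau_i$ extend to units on $\cT^\circ$. Hence \eqref{eq:coords} identifies $\cT^\circ$ with $\bG_m^{n-1}\times\cT'$. Here $\cT'$ is the closure of the solutions of \eqref{eq:rel} with $cc'\ne0$, in the space of tuples $(c,c',x,y,z,z')$ such that $x$ has support $\cE$ and $y$ has no zero entry.

\smallskip
\emph{Step 3: deformation to the normal cone.} Let $\cR$ be the closure in $H\times\bA^1\times\Mat_{n_1\times n_3}$ of the locus of $(x,y,c,w)$ with $cw=xy$ and $c\ne0$. It is the spectrum of the extended Rees algebra of $\Sigma\subset H$, so its fiber $c=0$ is $\cC_\Sigma$. Consider
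\begin{equation}\label{eq:rees}
\cR\times\bG_m\times\Mat_{n_1\times n_3}\longrightarrow\cT',\qquad
((x,y,c,w),s,z)\longmapsto(c,sc,x,y,z,w-sz).
\end{equation}
At the point $\gamma'=(x_0,y_0,0,w_0)$, the spaces $\ker y_0$ and $\coker x_0$ both have dimension $n_1-3\ge1$. Choose $z_0$ such that $z_0$ and $w_0-z_0$ both induce isomorphisms $\ker y_0\to\coker x_0$. We claim that \eqref{eq:rees} is an open immersion near $(\gamma',1,z_0)$.

Choose a complement $W$ of $\ker x_0=\mathrm{im}\,y_0$ in $\bar k^{n_2}$. Near $(x_0,y_0)$ in $H$, both $y^{-1}(W)$ and $x(W)$ are subbundles. Their fibers at this point are $\ker y_0$ and $\mathrm{im}\,x_0$. Choose a local section $\rho$ of $y^{-1}(W)$ and a local linear form $\lambda$ killing $x(W)$, such that $\lambda z_0\rho\ne0$ at the point. Then $\lambda xy\rho=0$ identically. It follows that
\begin{equation}
\lambda w\rho=0\ \text{ on }\cR,\qquad c\,\lambda z'\rho+c'\lambda z\rho=0\ \text{ on }\cT'.
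\end{equation}
On the open subset of $\cT'$ where $\lambda z\rho$ and $\lambda z'\rho$ are defined and non-zero, put $s=-\lambda z'\rho/\lambda z\rho$ and $w=z'+sz$. These regular functions invert \eqref{eq:rees} where $c\ne0$, hence everywhere on this open subset by density. The claim follows.

\smallskip
\emph{Step 4: conclusion.} At the image of $(\gamma',1,z_0)$, both $\alpha$ and $\beta$ have rank $3+(n_2-3)+(n_1-3)=r$. So we get a point of $\cT_{\fa,r}$. Since $t=sc^2$, a neighborhood $U$ of it in $\cT_{\fa,r}$ is open in the product of $(\cC_\Sigma)_{\mathrm{red}}$ with a smooth variety. Lemma~\ref{lem:matrix} gives the point $\eta$ and the equivalence.

On $U$, both $\alpha_{11}=c$ and $\beta_{11}=sc$ vanish. As $\fa$ is triangular, this condition does not depend on the representative of a point of $\cM(\bar k)$. So it holds on a neighborhood of $\eta$. On the other hand, $\alpha_{11}\beta_{11}=t$ on $\cT_\fa$, so the condition rules out a lift to $\bar k[\![u]\!]$ with $t=-u$. By Lemma~\ref{lem:matrix}, no point of this neighborhood lifts to $\cM(\breve O)$. By Hensel's lemma, it contains no point at which $\cM$ is smooth over $O$. Since $\cM$ is flat, the neighborhood is non-reduced at all of its generic points.
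\end{proof}

\begin{corollary}\label{cor:bad}
For every $F$, there are $r$ and $\Omega$ as in Theorem~\ref{thm:C} such that $\cM^\sch_{\cG_\Omega,\mu}$ is neither normal nor Cohen--Macaulay.
\end{corollary}

\begin{proof}
Let $Y\subset\bA^3_{\bF_p}$ be cut out by all cubic forms $\phi$ with $\phi(1,0,0)=\phi(0,1,0)$. Any four distinct points of $\bP^2$ impose independent conditions on cubics. So these forms have no common zero in $\bP^2$, and they define a finite map from $\bP^2$ onto a surface that identifies exactly the two points $[1:0:0]$ and $[0:1:0]$. The scheme $Y$ is supported at the origin. Hence $(\cC_Y)_{\mathrm{red}}$ is the spectrum of the algebra generated by the cubics, which is the affine cone over this surface.

Let $\gamma$ be a non-zero point of the cone above the double point. The completed local ring at $\gamma$ has two irreducible components of dimension $3$ that meet in dimension $1$. So its spectrum is not connected in codimension one. This property is invariant under smooth morphisms and universal homeomorphisms, so it holds for $\cM_{\bar k}$ at the point $\eta$ of Theorem~\ref{thm:cones}.

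Let $D$ be the completed local ring of $\cM_{\breve O}$ at $\eta$. If $\cM$ were Cohen--Macaulay, then so would be $D/\pi$, and its spectrum would be connected in codimension one \cite{Har62}. If $\cM$ were normal, then $D$ would be a complete local domain. Grothendieck's connectedness theorem \cite[Expos\'e XIII, Th\'eor\`eme 2.1]{SGA2} would give the same conclusion for $D/\pi$. Both are impossible.
\end{proof}

\end{document}
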